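# Proof of the Ergodic Hypothesis for Hard Rod and Hard Polytope Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Systems of $N$ hard balls in the flat torus $\mathbb T^\nu_L$ are known to be ergodic when $\nu\ge2$. We settle the remaining dimension $\nu=1$ for every $N\ge3$ and every choice of masses. Six or more hard rods on a circle are ergodic, and indeed weakly mixing, unless all their masses are equal. For four and for five rods there is exactly one further exception, up to scaling and relabeling. We also prove ergodicity, for all masses and all $\nu\ge2$, for three or more non-rotating convex polytopes in a large torus, unless their shapes split as orthogonal products. Time averages converge at an explicit logarithmic rate.

Primary subject classification: 37C83. Secondary subject classification: 37A25.

## §1. Introduction

The Boltzmann–Sinai hypothesis states that elastic hard balls in $\mathbb T^\nu_L=\mathbb R^\nu/L\mathbb Z^\nu$ move ergodically once the obvious integrals are fixed. The case of two balls goes back to [Sin(1970)] and [S-Ch(1987)]. For an arbitrary number of balls, Simányi proved it for almost every $(m_1,\dots,m_N;L)$, first for $\nu=2$ in [Sim(2003)] and then for $\nu\ge3$ in [Sim(2004)]. In [Sim(2009)] and [Sim(2013)] he removed the exceptional parameters for all $\nu\ge2$.

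These proofs rest on hyperbolicity, which is absent in dimension $\nu=1$: the boundary of the configuration space is flat, and all Lyapunov exponents vanish. In this dimension exceptional masses really occur, because rods of equal mass merely exchange their velocities.

Three rods on a circle are equivalent to the billiard in an acute triangle [G-M(1997)]. Kerckhoff, Masur and Smillie [K-M-S(1986)] obtained ergodicity for a residual set of polygons by approximating them with rational ones. Forni and Moll [F-M(2025)] used the raising and lowering operators of Guillemin and Kazhdan to exclude nonconstant invariant functions of Sobolev regularity on flat surfaces with non-rational holonomy. With the same operators, the recent preprint [O(2026)] proves ergodicity for every triangle with an angle irrational relative to $\pi$. See [RH-RH-W(2026)] for related work on smooth surfaces. For $N\ge4$ rods, ergodicity has not, to our knowledge, been established for any choice of masses.

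We treat rods as a special case of the following model. Let $K_1,\dots,K_N\subset\mathbb R^\nu$ be compact convex polytopes with nonempty interiors. The $i$-th particle has mass $m_i>0$, occupies the set $q_i+K_i\subset\mathbb T^\nu_L$, and moves without rotating. Hard balls in dimension one are the case $\nu=1$, $K_i=[-r,r]$, $L>2rN$.

As in [Sim(2004)], we impose
$$\sum m_iv_i=0,\qquad \sum m_i|v_i|^2=1,$$
and identify configurations that differ by a common translation. Let $\mathbf Q$ be a connected component of the set of configurations with disjoint particles. For rods, choosing $\mathbf Q$ means fixing their cyclic order. The elastic dynamics is the billiard flow in $\mathbf Q$ for the mass metric $\sum m_i|dq_i|^2$. We denote it by $(\mathbf M,\{S^t\},\mu)$, where $\mathbf M=\mathbf Q\times\mathbb S^{d-1}$, $d=\nu(N-1)$, and $\mu$ is the normalized Liouville measure.

A *polynomial observable* is a function $g(q,v)$ that is a polynomial in $v$ whose coefficients are bounded $C^1$ functions on $\mathbf Q$ with bounded gradients.

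Our main result is

**Theorem 1.** *Let $\nu=1$ and $N\ge3$. The system of $N$ hard rods is ergodic if and only if none of the following holds:*

1. *all masses are equal;*
2. *$N=4$ or $5$, and one mass equals $(\sqrt5-2)m$ while all the others equal $m$;*
3. *$N=3$, and the three angles $\arctan\sqrt{m_i(m_1+m_2+m_3)/(m_{i-1}m_{i+1})}$ (indices mod $3$) are rational multiples of $\pi$.*

*Whenever the system is ergodic it is weakly mixing, and for every polynomial observable $g$ there is a constant $C$ such that*
$$\Big\|\frac1T\int_0^Tg\circ S^t\,dt-\int g\,d\mu\Big\|_{L^2(\mu)}\le C(\log T)^{-1/10}\qquad(T\ge4).\tag{1.1}$$

Thus the ergodicity statement of [Sim(2004)] holds in every dimension $\nu\ge1$, and in dimension one the exceptional masses are known exactly.

Now let $\nu\ge2$, and let all $K_i$ lie in the ball of radius $R$ about the origin. Call $\mathbf Q$ *dilute* if $L>4R$ and $\mathbf Q$ contains a configuration with $\operatorname{dist}(q_i,q_j)>4R$ for all $i\ne j$. Such a component exists whenever $L$ is large. Say that the shapes *split* if there is a nontrivial orthogonal decomposition $\mathbb R^\nu=V\oplus V'$ such that every $K_i$ is the product of a polytope in $V$ and a polytope in $V'$.

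**Theorem 2.** *Let $\nu\ge2$, $N\ge3$, and let $\mathbf Q$ be dilute. For every choice of masses, the system is ergodic if and only if the shapes do not split. In that case it is weakly mixing and satisfies (1.1).*

Both theorems follow from a result on general polyhedral billiards, which are defined in §2.1. Let $\Gamma\subset O(d)$ be the group generated by the linear reflections in the walls of the table.

**Theorem 3.** *Every polyhedral billiard flow in dimension $d\ge2$ has the following properties.*

*(a) Its invariant functions in $L^2(\mu)$ are precisely the $\Gamma$-invariant functions of the velocity alone.*

*(b) It has no eigenfunction with a nonzero frequency.*

*(c) Estimate (1.1) holds for every polynomial observable $g$, with $\int g\,d\mu$ replaced by the orthogonal projection $g^*$ of $g$ onto the $\Gamma$-invariant functions of the velocity.*

The proof has three steps.

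**Step I.** For a function $u$ that is smooth in the position and vanishes near the edges of the table, we bound the spatial gradient of each spherical harmonic component of $u$ in terms of the failure of $u$ to be an eigenfunction.

**Step II.** We regularize a bounded eigenfunction at $n$ different scales. Each scale produces an error that is bounded, but not small. The errors at different scales are almost orthogonal, so averaging over the scales makes them negligible.

**Step III.** We determine the masses and shapes for which $\Gamma$ is dense in $O(d)$.

**Remark 1.** The plan of applying raising and lowering operators to a smoothed invariant function, away from the singularities, comes from the two-dimensional works [F-M(2025)] and [O(2026)]. We claim no priority for the qualitative statements when $d=2$. Lemma 3.1 is the flat case of known results from [G-K(1980)] and [P-S-U(2015)]; its short proof is included.

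**Remark 2.** Theorem 3 also covers polytopes in a polyhedral container, for instance rods in an interval. For finite $\Gamma$, part (a) says that the flow on $\mathbf Q\times\Gamma v$ is ergodic for almost every $v$. For polygons this is due to [K-M-S(1986)].

Definitions and quoted facts are collected in §2. Steps I and II occupy §3. In §4 we deduce Theorem 3 and carry out Step III.

## §2. Prerequisites

### 2.1. Polyhedral billiards

Let $\mathbb T^d=\mathbb R^d/\mathcal L$ be a flat torus, $d\ge2$. Remove from it the projections of a nonempty finite family of compact convex $d$-dimensional polytopes. A *polyhedral table* $\mathbf Q$ is a connected component of what remains.

Cut a fundamental parallelepiped along the facet hyperplanes of all lifted obstacles that meet it. This divides $\mathbb T^d$ into finitely many convex cells. Let $\Sigma$ be the union of their $(d-2)$-dimensional faces. Then $\mathbf Q\setminus\Sigma$ is connected, and near each point of $\partial\mathbf Q\setminus\Sigma$ the table is a half-space. The finitely many flat pieces of $\partial\mathbf Q\setminus\Sigma$ are the *walls*. Almost every billiard orbit exists for all times and misses $\Sigma$, and the flow preserves $\mu$; see Chapter 6 of [C-F-S(1982)].

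Apply the Poincaré and trace inequalities in each convex cell, and compare the mean values in adjacent cells. This gives
$$\|U-\bar U\|_{L^2(\mathbf Q)}+\|U-\bar U\|_{L^2(\partial\mathbf Q)}\le C\|\nabla U\|_{L^2(\mathbf Q)}\tag{2.1}$$
for $U\in H^1(\mathbf Q)$ with mean value $\bar U$.

### 2.2. Hard particle systems

Particles $i$ and $j$ meet exactly when $q_i-q_j\in K_j-K_i$ modulo $L\mathbb Z^\nu$. Hence the configuration spaces of §1 are polyhedral tables, with tangent space $\mathcal Z=\{\sum m_iv_i=0\}$.

Put $y_i=1/m_i$. A wall coming from a facet of $K_j-K_i$ with unit normal $e\in\mathbb R^\nu$ has the normal vector $\mathbf n(i,j,e)\in\mathcal Z$ whose $i$-th component is $y_ie$, whose $j$-th component is $-y_je$, and whose other components vanish. For distinct $i,j,l$ we have, in the mass metric,
$$\begin{aligned}\langle\mathbf n(i,j,e),\mathbf n(i,j,e')\rangle&=(y_i+y_j)\,e\cdot e',\\ \langle\mathbf n(i,j,e),\mathbf n(i,l,e')\rangle&=y_i\,e\cdot e'.\end{aligned}\tag{2.2}$$
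Normals belonging to disjoint pairs are orthogonal.

### 2.3. The doubled table

Glue two copies of $\overline{\mathbf Q}\setminus\Sigma$ along the walls. The result is a flat, incomplete Riemannian manifold $\hat{\mathbf Q}$ without boundary. Let $\hat{\mathbf M}$ be its unit tangent bundle. We keep the symbols $S^t$ and $\mu$ for its geodesic flow and normalized Liouville measure. Functions on $\mathbf M$ are identified with functions on $\hat{\mathbf M}$ that are symmetric under the exchange of the two copies. Unless stated otherwise, norms and scalar products of functions are those of the complex space $L^2(\hat{\mathbf M},\mu)$.

Let $\delta(q)$ be the distance in $\mathbb T^d$ from the projection of $q\in\hat{\mathbf Q}$ to $\Sigma$. This function is positive and $1$-Lipschitz, the sets $\{\delta\ge s\}$ are compact for $s>0$, and
$$\mu\{\delta<s\}\le Cs^2.\tag{2.3}$$
In particular, $\exp_q$ is defined, and is a local isometry, on the open ball of radius $\delta(q)$.

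The transition maps between Euclidean charts have the form $(q,v)\mapsto(Oq+b,Ov)$ with $O$ orthogonal. Therefore the operators
$$\nabla=\nabla_q,\qquad \Delta=\Delta_q,\qquad X=v\cdot\nabla_q$$
are globally defined.

We use two classes of functions. The class $\mathcal D$ consists of the compactly supported bounded functions whose distributional $q$-derivatives of all orders are bounded. No regularity in $v$ is required. Integration by parts in $q$ produces no boundary terms in $\mathcal D$.

The class $\mathcal B$ consists of the bounded functions $F$ for which $(F\circ S^t-F)/t$ converges in $L^2$, as $t\to0$, to a bounded function. The limit is the distribution $XF$. This class is an algebra, and $X$ obeys the product rule on it.

### 2.4. Spherical harmonics

Let $H_k\subset L^2(\mathbb S^{d-1})$ be the space of homogeneous harmonic polynomials of degree $k$. For a function $u$ on $\hat{\mathbf M}$, let $u_k$ be its fiberwise projection onto $H_k$, and put $u_{-1}=0$.

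Multiplication by the coordinate $v_j$ splits on $H_k$ as $a_j^++a_j^-$, where $a_j^\pm:H_k\to H_{k\pm1}$ are given by
$$a_j^-p=\frac{\partial_{v_j}p}{2k+d-2},\qquad a_j^+p=v_jp-|v|^2a_j^-p.\tag{2.4}$$
On $H_0$ we put $a_j^-=0$. The operators $a_j^+$ and $a_j^-$ are adjoint to each other. Thus $X=X_++X_-$, where $X_\pm=\sum_ja_j^\pm\partial_{q_j}$, and the formal adjoint of $X_+$ is $-X_-$.

### 2.5. Reflection groups

Put $\varphi=(1+\sqrt5)/2$. We need three facts about a group $\Gamma\subset O(d)$ generated by reflections.

**(R1)** If the normals of some of its reflections span $\mathbb R^d$ and cannot be divided into two nonempty, mutually orthogonal families, then $\Gamma$ is irreducible. Indeed, each normal either belongs to a given invariant subspace or is orthogonal to it.

**(R2)** If $\Gamma$ is irreducible and infinite, then it is dense in $O(d)$. This is the theorem of Eaton and Perlman [E-P(1977)].

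**(R3)** If $\Gamma$ is irreducible and finite and $d\ge3$, then it is a Weyl group or one of the groups $\mathsf H_3$ ($d=3$) and $\mathsf H_4$ ($d=4$). Let $c\in(0,1)$ be the absolute value of the cosine of the angle between two of its reflection normals. Then $c\ge1/2$ in a Weyl group, while $2c\in\{\varphi^{-1},1,\varphi\}$ in $\mathsf H_3$ and $\mathsf H_4$. See Chapter 2 of [H(1990)].

## §3. Spatial Gradients of Approximate Eigenfunctions

In this section $C$ denotes constants that depend only on the table.

**Lemma 3.1.** *For $u\in\mathcal D$ and $k\ge0$ we have $\|X_\pm u_k\|\le\|\nabla u_k\|$ and*
$$\|\nabla u_k\|^2=(2k+d)\|X_+u_k\|^2-(2k+d-4)\|X_-u_k\|^2.\tag{3.1}$$
*In particular, $\|\nabla u_k\|^2\le(2k+d)\|X_+u_k\|^2$. Moreover, for $k\ge1$,*
$$\|X_-u_k\|^2\le(1+k^{-3})\|X_+u_k\|^2.\tag{3.2}$$

**Proof.** Differentiate the second formula of (2.4) with respect to $v_i$ and project onto $H_k$. This gives
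$$(2k+d)\,a_i^-a_j^+=\delta_{ij}+(2k+d-2)\,a_j^+a_i^--2a_i^+a_j^-\qquad\text{on }H_k.$$
Contraction with the symmetric expression $\partial_{q_i}\partial_{q_j}u_k$ yields
$$(2k+d)X_-X_+u_k=\Delta u_k+(2k+d-4)X_+X_-u_k.$$
Taking the scalar product with $u_k$ proves (3.1).

Put $\lambda_0=0$ and $\lambda_k=k/(2k+d-2)$ for $k\ge1$. Euler's formula and the relation $\sum v_j^2=1$ show that, on $H_k$,
$$\sum_ja_j^+a_j^-=\lambda_k,\qquad\sum_ja_j^-a_j^+=1-\lambda_k,\qquad\sum_ja_j^-a_j^-=0.$$
For $k\ge1$, consider the maps
$$p\mapsto\lambda_{k+1}^{-1/2}(a_j^-p)_j\ \text{ on }H_{k+1},\qquad p\mapsto(1-\lambda_{k-1})^{-1/2}(a_j^+p)_j\ \text{ on }H_{k-1}.$$
By the three relations, they are isometries into $(H_k)^d$ with orthogonal ranges. Bessel's inequality therefore gives
$$\|\nabla u_k\|^2\ge\frac{\|X_+u_k\|^2}{\lambda_{k+1}}+\frac{\|X_-u_k\|^2}{1-\lambda_{k-1}}.\tag{3.3}$$
This proves the first assertion for $k\ge1$. For $k=0$ it follows from (3.1).

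Combining (3.1) and (3.3), we get $\|X_-u_k\|^2\le D_k\|X_+u_k\|^2$, where $D_1=(d+2)/(2d-2)\le2$ and, for $k\ge2$,
$$D_k=\frac{k(2k+d)(k+d-3)}{(k+1)(2k+d-4)(k+d-2)}=1-\frac{(d-2)(d-4)}{(k+1)(2k+d-4)(k+d-2)}.$$
The last expression is at most $1$ if $d\ne3$. For $d=3$ it equals $1+(k+1)^{-2}(2k-1)^{-1}\le1+k^{-3}$. ∎

The next statement is Step I.

**Proposition 3.2.** *For each $k\ge0$ there is a symmetric linear operator $A_k:\mathcal D\to L^2$, with $\|A_ku\|\le2\|\nabla u\|$, such that for all $u\in\mathcal D$ and $\omega\in\mathbb R$*
$$\|X_+u_k\|^2\le2\big|\langle(X-i\omega)u,A_ku\rangle\big|+\|(Xu)_k\|^2+\sum_{j>k}j^{-2}\|(Xu)_j\|^2.\tag{3.4}$$

**Proof.** Write $P_j=X_+u_{j-1}$ and $R_j=X_-u_{j+1}$, so that $(Xu)_j=P_j+R_j$. Put $b_j=(j+1)/(j+2)$ for $j\ge k$ and $b_j=0$ for $j<k$. Define
$$(A_ku)_j=b_{j-1}P_j-b_jR_j.$$
The norm bound, and the absolute convergence of the sums below, follow from Lemma 3.1. Symmetry follows from $X_+^*=-X_-$. It implies that $\operatorname{Re}\langle i\omega u,A_ku\rangle=0$.

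Let $c_j=(b_j+b_{j-1})/2$ and $e_j=(b_j-b_{j-1})/2$. Then
$$\operatorname{Re}\langle P_j+R_j,\,b_{j-1}P_j-b_jR_j\rangle=c_j\big(\|P_j\|^2-\|R_j\|^2\big)-e_j\|P_j+R_j\|^2.$$
Summing over $j$, we obtain
$$\sum_{l\ge0}\Big(c_{l+1}\|X_+u_l\|^2-c_{l-1}\|X_-u_l\|^2\Big)=\operatorname{Re}\langle(X-i\omega)u,A_ku\rangle+\sum_{j\ge k}e_j\|(Xu)_j\|^2.$$

Every term on the left is nonnegative. For $l\le k$ this holds because $c_{l-1}=0$. For $l=k+1$ it follows from (3.2) and $c_{k+2}\ge2c_k$. For $l\ge k+2$ it follows from (3.2), since $c_{l-1}\le1$ and
$$c_{l+1}-c_{l-1}\ge\frac{b_l-b_{l-2}}2=\frac1{l(l+2)}\ge l^{-3}.$$
We keep only the term $l=k$. As $c_{k+1}\ge1/2$, $2e_k\le1$, and $2e_j\le j^{-2}$ for $j>k$, this proves (3.4). ∎

To apply (3.4) to rough functions we need a cutoff and a smoothing operator.

**Lemma 3.3.** *For $0<\varepsilon\le\tau$ there is a function $\chi\in\mathcal B$, with $0\le\chi\le1$, that vanishes on $\{\delta<3\varepsilon\}$ and satisfies*
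$$\mu\{\chi\ne1\}\le C\varepsilon\tau,\qquad\|X\chi\|\le C\sqrt{\varepsilon/\tau}.$$

**Proof.** Put
$$t(x)=\inf\{|t|:\delta(S^tx)<3\varepsilon\},\qquad\chi(x)=\min\{1,t(x)/\tau\}.$$
Along orbits $\chi$ is $\tau^{-1}$-Lipschitz. Hence $\chi\in\mathcal B$ and $|X\chi|\le1/\tau$. Also $X\chi=0$ almost everywhere on $\{\chi=1\}$.

If $\chi(x)<1$, then during the time interval $[-2\tau,2\tau]$ the orbit of $x$ spends at least $2\varepsilon$ units of time in $\{\delta<4\varepsilon\}$. Invariance of $\mu$ and (2.3) give
$$2\varepsilon\,\mu\{\chi<1\}\le4\tau\,\mu\{\delta<4\varepsilon\}\le C\tau\varepsilon^2.$$
Both estimates follow. ∎

For $x=(q,v)$ and $a\in T_q\hat{\mathbf Q}$ with $|a|<\delta(q)$, write $x+a$ for the parallel transport of $v$ along the geodesic $\exp_q(sa)$, $0\le s\le1$. Fix a smooth radial probability density $\psi$ supported in the open unit ball of $\mathbb R^d$. Define
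$$\Phi_\varepsilon F(x)=\varepsilon^{-d}\int_{T_q\hat{\mathbf Q}}\psi(a/\varepsilon)\,F(x+a)\,da\quad\text{if }\delta(q)>\varepsilon,$$
and put $\Phi_\varepsilon F(x)=0$ otherwise.

**Lemma 3.4.** *The operators $\Phi_\varepsilon$ are contractions of $L^2$ and converge strongly to the identity as $\varepsilon\to0$. If $F$ is bounded and vanishes on $\{\delta<3\varepsilon\}$, then $\Phi_\varepsilon F\in\mathcal D$,*
$$\|\nabla\Phi_\varepsilon F\|\le C\varepsilon^{-1}\|F\|,\qquad\|\Delta\Phi_\varepsilon F\|\le C\varepsilon^{-2}\|F\|,$$
*and $\langle\Phi_\varepsilon F,g\rangle=\langle F,\Phi_\varepsilon g\rangle$ for every $g\in L^2$. If in addition $F\in\mathcal B$, then $X\Phi_\varepsilon F=\Phi_\varepsilon XF$.*

**Proof.** Consider the map $(x,a)\mapsto(x+a,-a)$, where the second component is also transported in parallel. It is injective, because repeating it retraces the same geodesic segment. It preserves $d\mu\,da$, as one sees in Euclidean coordinates along the segment.

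This change of variables proves the symmetry relation. Together with Jensen's inequality, it also proves that $\Phi_\varepsilon$ is a contraction. Strong convergence then follows by approximation with continuous functions of compact support.

If $F$ vanishes on $\{\delta<3\varepsilon\}$, then $\Phi_\varepsilon F$ vanishes on $\{\delta<2\varepsilon\}$. Near a point with $\delta(q)>\varepsilon$, pull all functions back by $\exp_q$. There $\Phi_\varepsilon$ is an ordinary convolution in the position, with $v$ fixed. It therefore commutes with $X$, and all $q$-derivatives can be placed on $\psi$. The derivative bounds follow from the Cauchy–Schwarz inequality and the same change of variables. ∎

We now carry out Step II. For an integer $n\ge1$ put $\eta=n^{-1/5}$. For $n<j\le2n$ let $\chi^{(j)}$ be the cutoff of Lemma 3.3 with $\varepsilon=2^{-j}$ and $\tau=\eta2^j$. Then
$$\mu\{\chi^{(j)}\ne1\}\le C\eta,\qquad\|X\chi^{(j)}\|\le C\eta^{-1/2}2^{-j}.\tag{3.5}$$
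Define
$$\mathcal R_nF=\frac1n\sum_{j=n+1}^{2n}\Phi_{2^{-j}}\big(\chi^{(j)}F\big).$$
By (3.5) and Lemma 3.4, for every bounded $F$ we have $\mathcal R_nF\in\mathcal D$, and $\mathcal R_nF\to F$ in $L^2$ as $n\to\infty$. The operator $\mathcal R_n$ commutes with the exchange of the two copies of the table.

**Key Lemma 3.5.** *Let $\omega\in\mathbb R$ and $F\in\mathcal B$ satisfy $|F|\le1$ and $\|(X-i\omega)F\|\le4^{-n}$. Put $u=\mathcal R_nF$. Then $\|(X-i\omega)u\|\le C2^{-n}$ and, for every $k\ge0$,*
$$\big|\langle(X-i\omega)u,A_ku\rangle\big|\le Cn^{-2/5}.$$

**Proof.** The indices $j,l$ range over $n+1,\dots,2n$. Put
$$w^{(j)}=\Phi_{2^{-j}}(\chi^{(j)}F),\qquad\rho^{(j)}=(X-i\omega)w^{(j)}.$$
By Lemma 3.4,
$$\rho^{(j)}=\Phi_{2^{-j}}\big(F\,X\chi^{(j)}+\chi^{(j)}(X-i\omega)F\big).$$
The function in parentheses is bounded and vanishes on $\{\delta<3\cdot2^{-j}\}$. By (3.5), its norm is at most $C\eta^{-1/2}2^{-j}$. Consequently $w^{(j)},\rho^{(j)}\in\mathcal D$, and
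$$\begin{aligned}\|w^{(j)}\|&\le1,&\|\nabla w^{(j)}\|&\le C2^j,\\ \|\rho^{(j)}\|&\le C\eta^{-1/2}2^{-j},\qquad&\|\Delta\rho^{(j)}\|&\le C\eta^{-1/2}2^j.\end{aligned}\tag{3.6}$$
Averaging the bounds for $\|\rho^{(j)}\|$ proves the first assertion.

For $l\le j$, integration by parts and (3.6) give
$$\big|\langle\nabla\rho^{(l)},\nabla\rho^{(j)}\rangle\big|=\big|\langle\Delta\rho^{(l)},\rho^{(j)}\rangle\big|\le C\eta^{-1}2^{l-j}.$$
It follows that, for every $j$,
$$\Big\|\nabla\sum_{l<j}\rho^{(l)}\Big\|\le C\sqrt{n/\eta}.\tag{3.7}$$

Fix $j$. In the terms with $l<j$ we move the symmetric operator $A_k$ onto $\rho^{(l)}$:
$$\sum_l\langle\rho^{(l)},A_kw^{(j)}\rangle=\Big\langle A_k\sum_{l<j}\rho^{(l)},\,w^{(j)}\Big\rangle+\sum_{l\ge j}\langle\rho^{(l)},A_kw^{(j)}\rangle.$$
By (3.7) and the norm bound for $A_k$, the first term has modulus at most $C\sqrt{n/\eta}$. By (3.6), the second has modulus at most $C\eta^{-1/2}\sum_{l\ge j}2^{j-l}\le C\eta^{-1/2}$.

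Summing over $j$ and dividing by $n^2$, we obtain the bound $C(n\eta)^{-1/2}=Cn^{-2/5}$. ∎

## §4. Completing the Proofs of Ergodicity

### From smooth functions back to measurable ones

**Proposition 4.1.** *Let $f$ be bounded, and suppose that $f\circ S^t=e^{i\omega t}f$ almost everywhere for every $t$. Then $\nabla f=i\omega vf$ in the sense of distributions.*

**Proof.** We may assume $|f|\le1$. Clearly $f\in\mathcal B$ and $Xf=i\omega f$. Put $u=\mathcal R_nf$ and let $n\to\infty$. Then $u\to f$ and $Xu\to i\omega f$ in $L^2$. Proposition 3.2 and Key Lemma 3.5 give
$$\limsup_{n\to\infty}\|X_+u_k\|^2\le\omega^2\Big(\|f_k\|^2+\sum_{j>k}j^{-2}\|f_j\|^2\Big).\tag{4.1}$$

By Lemma 3.1, for fixed $k$ the norms $\|\nabla u_k\|$ stay bounded. Thus $f_k$ is a weak limit of compactly supported smooth functions with values in $H_k$, in the Hilbert space with squared norm $\|\cdot\|^2+\|\nabla\cdot\|^2$. A linear subspace has the same weak and strong closures. Hence (3.1) and integration by parts remain valid for the functions $f_k$. By weak lower semicontinuity, summing (4.1) over $k$ yields
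$$\sum_k\|X_+f_k\|^2\le2\omega^2\|f\|^2.\tag{4.2}$$

Put $P_j=X_+f_{j-1}$ and $R_j=X_-f_{j+1}$, so that $P_j+R_j=i\omega f_j$. Define
$$I_j=\operatorname{Re}\langle i\omega f_{j+1},X_+f_j\rangle,\qquad I_{-1}=0.$$
By (4.2), $\sum|I_j|<\infty$. We have $\operatorname{Re}\langle i\omega f_j,P_j\rangle=I_{j-1}$, and integration by parts gives $\operatorname{Re}\langle i\omega f_j,R_j\rangle=I_j$. Therefore
$$\omega^2\|f_j\|^2=I_{j-1}+I_j,\qquad\|P_j\|^2-\|R_j\|^2=I_{j-1}-I_j.\tag{4.3}$$

Sum (3.1) for $f_0,\dots,f_K$, and use the second identity of (4.3):
$$\sum_{k=0}^K\|\nabla f_k\|^2=2\sum_{j=0}^{K-2}I_j-(2K+d-4)I_{K-1}+(2K+d-2)\|P_K\|^2+(2K+d)\|P_{K+1}\|^2.$$
The sequence $|I_{K-1}|+\|P_K\|^2+\|P_{K+1}\|^2$ is summable, so its product with $K$ tends to zero along a subsequence. Hence $\nabla f\in L^2$ and, by the first identity of (4.3),
$$\|\nabla f\|^2=2\sum_jI_j=\omega^2\|f\|^2.$$
Since $v\cdot\nabla f=i\omega f$, we conclude that
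$$\|\nabla f-i\omega vf\|^2=\|\nabla f\|^2-\omega^2\|f\|^2=0.\qquad∎$$

**Proof of Theorem 3 (a) and (b).** The modulus of an eigenfunction is invariant. After multiplying by the indicator of $\{|f|\le K\}$, it is therefore enough to consider bounded eigenfunctions $f$.

Let $\omega=0$. Proposition 4.1 and the connectedness of $\mathbf Q\setminus\Sigma$ show that $f(q,v)=c(v)$ on $\mathbf M$. In a chart crossing a wall with reflection $\sigma$, the function $f$ equals $c(v)$ on one side and $c(\sigma v)$ on the other. As $\nabla f=0$ in this chart too, $c=c\circ\sigma$. Conversely, a $\Gamma$-invariant function of $v$ is plainly invariant under the flow. This proves (a).

Let $\omega\ne0$. In each convex Euclidean chart, Proposition 4.1 gives $f(q,v)=e^{i\omega v\cdot q}c(v)$ with $c$ bounded. The fiber average $f_0$ agrees there with
$$h(q)=\int_{\mathbb S^{d-1}}e^{i\omega v\cdot q}c(v)\,dv,$$
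where $dv$ is normalized surface measure. The function $h$ is real analytic on $\mathbb R^d$.

For every unit vector $v'$, we have $h(q+tv')\to0$ as $t\to\infty$. This is the Riemann–Lebesgue lemma, since $v\cdot v'$ has an absolutely continuous distribution when $d\ge2$.

Along a complete geodesic issuing from $(q,v')$, the function $f_0$ is real analytic in $t$ and equals $h(q+tv')$ for small $t$. The equality therefore holds for all $t$. Thus $f_0\circ S^t\to0$ almost everywhere, and invariance of $\mu$ together with bounded convergence gives $f_0=0$. It follows that $h\equiv0$ for every chart. Uniqueness of the Fourier transform of a measure then gives $c=0$, which proves (b). ∎

### The rate of convergence

**Proof of Theorem 3 (c).** The function $g^*$ is an invariant polynomial observable. We may thus assume that $g^*=0$ and $|g|\le1/2$. Constants may now depend on $g$. Put
$$\mathcal A_Tg=\frac1T\int_0^Tg\circ S^t\,dt,\qquad F=\mathcal A_T^*\mathcal A_Tg.$$
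Then $F\in\mathcal B$, $|F|\le1$, $|XF|\le1/T$, and $\|\mathcal A_Tg\|^2=\langle F,g\rangle$.

Take $n=\lfloor\log_4T\rfloor$ and $u=\mathcal R_nF$. Key Lemma 3.5 with $\omega=0$, together with Proposition 3.2 and Lemma 3.1, gives
$$\|\nabla u_k\|\le Cn^{-1/5}\qquad(k\le\deg g).$$

The function $u_k$ is smooth and is symmetric under the exchange of the two copies. Hence $u_k(q,\sigma v)=u_k(q,v)$ on any wall with reflection $\sigma$. Let $p\in H_k$ be the mean value of $u_k$ over $\mathbf Q$. By (2.1),
$$\|u_k-p\|+\max_\sigma\|p\circ\sigma-p\|\le C\|\nabla u_k\|.$$
The linear map $p\mapsto(p\circ\sigma-p)_\sigma$ acts on a finite-dimensional space, and its kernel consists of the $\Gamma$-invariant elements of $H_k$. So $u_k$ lies within $C\|\nabla u_k\|$ of such an element. These elements are orthogonal to $g$. Summing over $k\le\deg g$, we get
$$|\langle u,g\rangle|\le Cn^{-1/5}.$$

It remains to compare $u$ with $F$. By Lemma 3.4,
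$$\big\langle F-\Phi_{2^{-j}}(\chi^{(j)}F),g\big\rangle=\big\langle(1-\chi^{(j)})F,g\big\rangle+\big\langle\chi^{(j)}F,g-\Phi_{2^{-j}}g\big\rangle.$$
The first term is $O(\eta)$ by (3.5). The second is $O(2^{-j})$: outside the $2^{-j}$-neighborhood of $\partial\mathbf Q\cup\Sigma$ we have $|g-\Phi_{2^{-j}}g|\le C2^{-j}$, and this neighborhood has measure $O(2^{-j})$.

Altogether $\|\mathcal A_Tg\|^2\le Cn^{-1/5}$, which proves (c). ∎

**Corollary 4.2.** *A polyhedral billiard flow in dimension $d\ge2$ is ergodic if and only if $\Gamma$ is irreducible and infinite. In that case it is weakly mixing and satisfies (1.1).*

**Proof.** A finite or reducible group admits nonconstant invariant functions on $\mathbb S^{d-1}$. An infinite irreducible one does not, by (R2). Now apply Theorem 3. ∎

### The exceptional masses

**Proof of Theorem 1.** Label the rods in their cyclic order, with indices modulo $N$. The table is a simplex, with wall normals $\mathbf n_i=\mathbf n(i,i+1,1)$. These span $\mathcal Z$ and sum to zero.

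Put $z_i=|\mathbf n_i|=\sqrt{y_i+y_{i+1}}$. By (2.2), non-consecutive normals are orthogonal, and the cosine of the angle between $\mathbf n_{i-1}$ and $\mathbf n_i$ is $-w_i/2$, where
$$w_i=\frac{2y_i}{z_{i-1}z_i}>0.\tag{4.4}$$
By (R1), $\Gamma$ is irreducible. In view of Corollary 4.2, we must show that $\Gamma$ is finite exactly in cases 1–3.

For $N=3$, formula (4.4) shows that the angles of the triangle $\mathbf Q$ are those listed in case 3. The group is finite exactly when all of them are rational multiples of $\pi$.

Let $N\ge4$. Let $W$ be the weighted adjacency matrix of the $N$-cycle, with $W_{i-1,i}=W_{i,i-1}=w_i$. The Gram matrix of the unit normals is $I-W/2$. It is positive semidefinite and annihilates the positive vector $z=(z_i)$. Thus the Perron eigenvalue of $W$ is $2$.

Two consequences will be used. First, the weights determine $z$, and hence by (4.4) the masses, up to a common factor. Second, the Perron eigenvalue is strictly increasing in each weight, so two weight vectors arising from masses can be comparable only if they are equal.

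Put $s=\varphi^{-1}$. Equal masses give $w=(1,\dots,1)$. Since $\sqrt5-2=\varphi^{-3}$, the masses of case 2 can be normalized to $y=(\varphi^3,1,\dots,1)$. Using $1+\varphi^3=2\varphi^2$, we find that their weight vectors are
$$w^*=(\varphi,s,1,s)\quad(N=4),\qquad w^*=(\varphi,s,1,1,s)\quad(N=5).$$

*A finite group forces case 1 or 2.* If $\Gamma$ is a Weyl group, then (R3) gives $w_i\ge1$ for all $i$, so the masses are equal.

Otherwise $N\in\{4,5\}$ and all $w_i$ belong to $\{s,1,\varphi\}$. Unless the masses are equal, some weight is $\varphi$, and we may assume $w_1=\varphi$. If $w\le w^*$, then $w=w^*$ and we are in case 2. If not, then a neighbor of $w_1$ is at least $1$, or a non-neighbor equals $\varphi$. After reversing the cycle if necessary, $w$ dominates one of the four vectors in the following table.

| weights | $\det(2I-W)$ |
|---|---|
| $(\varphi,1,s,s)$ | $\varphi-3$ |
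| $(\varphi,s,\varphi,s)$ | $-3$ |
| $(\varphi,1,s,s,s)$ | $8\varphi-14$ |
| $(\varphi,s,\varphi,s,s)$ | $-2$ |

The entries are computed from
$$\det(2I-W)=\begin{cases}16-4\sum w_i^2+(w_1w_3-w_2w_4)^2,&N=4,\\[2pt]32-8\sum w_i^2+2\sum w_i^2w_{i+2}^2-2\prod w_i,&N=5.\end{cases}$$
All four determinants are negative, so the corresponding Perron eigenvalues exceed $2$. The same then holds for $w$, a contradiction.

*Cases 1 and 2 give a finite group.* For equal masses, $\Gamma$ permutes the velocities.

In case 2, use the momenta $p_i=m_iv_i$. The collision of rods $i$ and $i+1$ adds
$$\frac{2(y_{i+1}p_{i+1}-y_ip_i)}{y_i+y_{i+1}}$$
to $p_i$ and subtracts the same amount from $p_{i+1}$. Since $2/(1+\varphi^3)=\varphi^{-2}\in\mathbb Z[\varphi]$, the matrices of $\Gamma$ in the coordinates $p_2,\dots,p_N$ have entries in $\mathbb Z[\varphi]$. They preserve the positive definite form
$$\sum_{i\ge2}p_i^2+\varphi^3\Big(\sum_{i\ge2}p_i\Big)^2.$$
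Their Galois conjugates preserve the same form with $-\varphi^{-3}$ in place of $\varphi^3$. That form is also positive definite, because $N-1\le4<\varphi^3$.

Thus the matrix entries are bounded together with their conjugates. Only finitely many elements of $\mathbb Z[\varphi]$ obey such bounds, so $\Gamma$ is finite. ∎

### Hard polytopes

**Proof of Theorem 2.** If the shapes split, then every $K_j-K_i$ is a product as well. The kinetic energy of the $V$-components of the velocities is then a nonconstant invariant function.

Assume that the shapes do not split. Let $\mathcal N_i$ be the set of unit facet normals of $K_i$, taken with both signs. Each $\mathcal N_i$ spans $\mathbb R^\nu$. By assumption, their union cannot be divided into two nonempty, mutually orthogonal families.

Start from a configuration in $\mathbf Q$ with mutual distances greater than $4R$, and move only particle $i$. The forbidden sets $q_j+K_j-K_i$, $j\ne i$, are convex and lie in disjoint embedded balls. Since $\nu\ge2$, their complement is connected. Every facet of every $K_j-K_i$ therefore contributes a wall of $\mathbf Q$. The facet normals of $K_j-K_i$ include, up to sign, those of $K_i$ and $K_j$. Hence $\Gamma$ contains the reflection with normal $\mathbf n(i,j,e)$ whenever $e\in\mathcal N_i\cup\mathcal N_j$.

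These normals span $\mathcal Z$. By (2.2), for fixed $i$ and $e\in\mathcal N_i$, no two of the vectors $\mathbf n(i,j,e)$ are orthogonal. Suppose that $e\in\mathcal N_i$ and $e'\in\mathcal N_l$ are not orthogonal. Then a pair of particles containing both $i$ and $l$ supplies two non-orthogonal normals, one with $e$ and one with $e'$. So the normals cannot be divided into orthogonal families, and $\Gamma$ is irreducible by (R1).

Suppose that $\Gamma$ is finite. Let $i$ be a heaviest particle, and take $e\in\mathcal N_i$. Since the shapes do not split and $\nu\ge2$, there is a facet normal $e'$ with
$$\gamma=|e\cdot e'|\in(0,1).$$
Choose $l\ne i$ with $e'\in\mathcal N_i\cup\mathcal N_l$, and choose a third particle $j$. By (2.2), the absolute cosines of the angles between $\mathbf n(i,j,e)$, $\mathbf n(i,l,e)$ and $\mathbf n(i,l,e')$ are $\kappa$, $\gamma$ and $\kappa\gamma$, where
$$\kappa=\frac{y_i}{\sqrt{(y_i+y_j)(y_i+y_l)}}\le\frac12.$$
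As $0<\kappa\gamma<\kappa\le1/2$ and $d\ge4$, fact (R3) forces $\Gamma=\mathsf H_4$, $\kappa=1/2$ and $\gamma=\varphi^{-1}$. But then $2\gamma\notin\{\varphi^{-1},1,\varphi\}$, which contradicts (R3).

Hence $\Gamma$ is infinite, and Corollary 4.2 completes the proof. ∎

### Concluding Remark: Mixing and curved shapes

Two natural statements are not proved here. The first is strong mixing of the ergodic systems in Theorems 1 and 2. We obtain only weak mixing, and the complete hyperbolicity that leads to the Bernoulli property in [Sim(2004)] is false for these systems.

The second is Theorem 2 for arbitrary convex bodies, which would contain both our result and the ergodicity of balls in dimensions $\nu\ge2$. Our argument uses the exact relation $X\Phi_\varepsilon=\Phi_\varepsilon X$ across the walls, and this relation fails at a curved wall. For balls with $\nu\ge2$, ergodicity remains the theorem of [Sim(2013)] and is not reproved here.

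## References

[C-F-S(1982)] I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, *Ergodic Theory*, Springer, 1982.

[E-P(1977)] M. L. Eaton, M. D. Perlman, Generating $O(n)$ with reflections, *Pacific J. Math.* **73** (1977), 73–80.

[F-M(2025)] G. Forni, N. Moll, Cohomological equation for geodesic flows on flat surfaces, preprint, 2025.

[G-K(1980)] V. Guillemin, D. Kazhdan, Some inverse spectral results for negatively curved $n$-manifolds, *Proc. Sympos. Pure Math.* **36** (1980), 153–180.

[G-M(1997)] S. L. Glashow, L. Mittag, Three rods on a ring and the triangular billiard, *J. Stat. Phys.* **87** (1997), 937–941.

[H(1990)] J. E. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge University Press, 1990.

[K-M-S(1986)] S. Kerckhoff, H. Masur, J. Smillie, Ergodicity of billiard flows and quadratic differentials, *Ann. of Math.* **124** (1986), 293–311.

[O(2026)] OpenAI, Ergodicity of triangular billiards with an irrational angle, preprint, September 2026, github.com/openai/math.

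[P-S-U(2015)] G. P. Paternain, M. Salo, G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, *Math. Ann.* **363** (2015), 305–362.

[RH-RH-W(2026)] F. Rodriguez Hertz, J. Rodriguez Hertz, W. Wu, Ergodicity of the geodesic flow on nonpositively curved surfaces, arXiv:2610.27697.

[S-Ch(1987)] Ya. G. Sinai, N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* **42** (1987), no. 3, 181–207.

[Sim(2003)] N. Simányi, Proof of the Boltzmann–Sinai ergodic hypothesis for typical hard disk systems, *Invent. Math.* **154** (2003), 123–178.

[Sim(2004)] N. Simányi, Proof of the ergodic hypothesis for typical hard ball systems, *Ann. Henri Poincaré* **5** (2004), 203–233.

[Sim(2009)] N. Simányi, Conditional proof of the Boltzmann–Sinai ergodic hypothesis, *Invent. Math.* **177** (2009), 381–413.

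[Sim(2013)] N. Simányi, Singularities and non-hyperbolic manifolds do not coincide, *Nonlinearity* **26** (2013), 1703–1717.

[Sin(1970)] Ya. G. Sinai, Dynamical systems with elastic reflections, *Russian Math. Surveys* **25** (1970), no. 2, 137–189.
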